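# Time-Periodic Navier–Stokes Flows without Inertial Manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** The inertial manifold problem asks whether the long-time dynamics of the 2D Navier–Stokes equations takes place on a finite-dimensional Lipschitz manifold. We give a negative answer for smooth time-periodic forces on the torus. We construct such a force, a periodic solution, and a homoclinic orbit which returns to it faster than any exponential. No finite-dimensional Lipschitz manifold contains the attractor. The main idea is to add to a fixed flow a sequence of oscillatory shears whose amplitudes decay faster than every power of their wave numbers. The same construction gives smooth time-periodic flows of arbitrarily small amplitude in which a passive scalar decays superexponentially, and periodic Navier–Stokes flows whose Floquet solutions are incomplete.

## 1. Introduction

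The global attractor of the 2D Navier–Stokes equations has finite fractal dimension. It is natural to hope that the motion on it is governed by finitely many ordinary differential equations. Foias, Sell and Temam [FST] made this precise through the notion of an *inertial manifold*, a finite-dimensional invariant Lipschitz manifold which attracts all orbits exponentially. Its existence for the Navier–Stokes equations has been a central open question since the 1980s; see the survey [Ze].

The known constructions use a spectral gap [FST] or spatial averaging [MPS]. They apply to regularized models, such as the hyperviscous equations [GG]. Time-periodic forces on spheres are studied in [VN]. Counterexamples exist for abstract parabolic equations [EKZ] and for specially designed reaction–diffusion–advection systems [KZ]. There, two orbits on the attractor approach each other superexponentially, and the nonlinearity is built to make this happen. We use the same obstruction, but here the nonlinearity is given and only the force can be chosen.

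Two linear questions are closely related. One problem on Yudovich's list [Yu2] is the completeness of the Floquet solutions for a periodic viscous flow; see [Ku] for the general theory. The other is the Batchelor scale conjecture of Miles and Doering [MD], according to which a diffusing scalar stirred by a regular flow cannot decay superexponentially. Rowan [Ro] obtained superexponential decay with a bounded velocity in dimension two, a Lipschitz velocity in dimension three, and a spatially smooth velocity in dimension four. Those flows are not periodic in time.

Li and Lin [LL] showed that one oscillatory shear of high wave number, negligible in the velocity norm, changes the spectrum of Couette flow. We use infinitely many oscillatory shears. Those of wave number about $k$ keep a disturbance on course while it passes through wave number $k$, and the disturbance moves on to infinite wave number. Theorem 6.1 gives superexponential decay for the scalar equation and for the linearized Navier–Stokes equations, in $C^\infty$ time-periodic planar flows. Our main result, Theorem 7.1, gives a smooth time-periodic force with no inertial manifold.

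Three points should be made clear.

1. The force depends periodically on time, and the boundary conditions are periodic. Steady forces and no-slip walls are not covered.
2. Very weak shears suffice because advection–diffusion is strongly non-normal. Our approximate solutions are pseudomodes of the kind introduced by Davies [Da], and the dual estimate uses Hörmander's bracket condition; see [DSZ].
3. The main difficulty is periodicity. A shear used once returns in every period and meets the disturbance at all other wave numbers. We choose the wave vectors so that these encounters are harmless.

Section 2 sets up the problem. Section 3 selects the oscillatory shears, Section 4 constructs approximate solutions, and Section 5 removes their error. Sections 6 and 7 contain the two theorems. A controllability lemma is proved in the Appendix.

## 2. Mathematical Formulation

We work on $\mathbb T^2=(\mathbb R/2\pi\mathbb Z)^2$ with mean-zero velocity, and scale the viscosity to $1$. Write $\mathbf x=(x,y)$, $e_p=e^{ip\cdot\mathbf x}$, $D=-i\nabla$ and $\{f,g\}=f_xg_y-f_yg_x$. The operator $\Delta^{-1}$ vanishes on constants, and $\|\cdot\|$ is the $L^2$ norm in space or in space-time. The vorticity equation is
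$$\partial_t\omega+\{\Delta^{-1}\omega,\omega\}=\Delta\omega+F.\tag{2.1}$$

Let $F$ be smooth and $T$-periodic. The global attractor $\mathfrak A$ of the period map consists of the values at $t=0$ of the solutions bounded on $\mathbb R$. The section at $t=0$ of any inertial manifold contains $\mathfrak A$. A *finite-dimensional Lipschitz manifold* is a set which, near each of its points, is a Lipschitz graph over a finite-dimensional subspace. This includes all finite-dimensional $C^1$ submanifolds.

For any smooth $T$-periodic stream function $\psi$, the vorticity $\Delta\psi$ solves (2.1) with a smooth $T$-periodic $F$. A perturbation $w$ satisfies
$$\partial_tw+B(\psi,w)+\{\Delta^{-1}w,w\}=\Delta w,\tag{2.2}$$
where
$$B(\psi,w)=\{\psi,w\}+\kappa\{\Delta^{-1}w,\Delta\psi\}$$
and $\kappa=1$. We also consider
$$\partial_tw+B(\psi,w)=\Delta w,\qquad\kappa\in\{0,1\}.\tag{2.3}$$
For $\kappa=0$ this is the passive scalar equation with velocity $u=\nabla^\perp\psi$.

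**The background.** Fix nonzero $A_1,A_2,A_3$ and put
$$\psi_*=A_1\cos2y+A_2\cos x+A_3\cos(x+2y).$$
The three cosines have no common zero. Call their wave vectors $q_1,q_2,q_3$, and let $\mathcal P$ be the set of lattice vectors parallel to none of them. A *background* is a function $\psi_0=\psi_*+\psi_1$, where $\psi_1(\mathbf x,t)$ has bounded derivatives of all orders and spatial frequencies in $\mathcal P$.

**The decay rate.** Let $t_0$ be large, $t_1=t_0+1$ and $T\ge1$. Put
$$k(t)=t^{20},\qquad\phi(t)=\int_{t_1}^tk(s)^2ds,\qquad P_\psi=\partial_t-\Delta-k(t)^2+B(\psi,\cdot).$$
Then $w=e^{-\phi}W$ solves (2.3) exactly when $P_\psi W=0$.

**Windows.** Define
$$s_0=t_0,\quad k_i=k(s_i),\quad\Lambda_i=k_i^{39/40},\quad L_i=\log^2k_i,\quad s_{i+1}=s_i+\Lambda_i^{-1}.$$
The $i$-th *window* is $I_i=[s_i-4/\Lambda_i,\,s_i+4/\Lambda_i]$. Windows whose indices differ by $10$ or more are disjoint, and $\#\{i:k_i\le k\}=O(k^{41/40})$. On $I_i$ and on the windows meeting it,
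$$|k(t)-k_i|\le1,\qquad|k(t)^2-k_i^2|\le C\Lambda_i.\tag{2.4}$$
Fix $\zeta\in C_c^\infty(-2,2)$ equal to $1$ on $[-1,1]$, and set $\zeta_i(t)=\zeta(\Lambda_i(t-s_i))$. Then $\sum\zeta_i^2\ge1$ on $[t_0,\infty)$.

In a fixed window we write $k,\Lambda,L$ for $k_i,\Lambda_i,L_i$, and put $d=k^{1/4}$. The notation $\alpha\lesssim\beta$ means $\alpha\le L^C\beta$ for large $k$. Unless stated otherwise, $C$ is absolute. The required size of $k$ then depends only on $\psi_*$, on the integer $N_0$ fixed below, and on bounds for $\psi_1$ *within time $2$ of the window*. In particular it does not depend on $T$.

## 3. The Sequence of Oscillatory Shears

There is $c_0>0$ such that every point lies on a closed line $q_\nu\cdot\mathbf x=\text{const}$ with $|\cos q_\nu\cdot\mathbf x|\ge c_0$. Near such a line, use positively oriented orthonormal coordinates $(X,Y)$ in which the line is $Y=0$. Let $V$ be the $X$-average of the $X$-component of the velocity. The term $\psi_1$ does not contribute to $V$.

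Put $\Sigma(m)=\{|Y|<my_*\}$. For a small fixed $y_*$, the strip $\Sigma(4)$ is an embedded cylinder on which
$$|V_Y|\ge c>0.\tag{3.1}$$
This inequality and the sign of $V_Y$ persist under $C^2$-small changes of the stream function.

For each window choose $O(L)$ such lines whose strips $|Y|\le1/L$ cover $\mathbb T^2$. A window together with one of its lines is a *cell*. To each cell we attach $32$ indices $j$, called *beams*. Beam $j$ will have a wave vector $\xi_j=(\xi_X,\xi_Y)$ with
$$|\xi_j|=k,\qquad\xi_X>0,\qquad\xi_YV_Y<0,\tag{3.2}$$
such that $e^{i\xi_XX}$ is periodic on the line. The angle between $\xi_j$ and the $X$-axis lies in $[1/L,2/L]$.

Within this range assign to each beam an arc of directions of length $L^{-3}$. We require the arcs to be at least $L^{-3}$ apart, modulo $\pi$, whenever the window indices differ by at most $20$. A greedy choice does this, since each arc has to avoid only $O(L)$ others.

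A beam $l$ of window $i'$ is a *rival* of window $i$ if $k_i^{9/10}\le k_{i'}\le k_i^{10/9}$ and $I_{i'}+nT$ meets $I_i$ for some integer $n\ne0$. The frequencies *allowed* in window $i$ form the symmetric set
$$\mathcal A_i=\big\{p\in\mathbb Z^2:\ 0<|p|\le3k_i,\ \ \big||p\pm\xi_l|-|\xi_l|\big|\ge k_i^{0.3}\text{ for all rivals }l\big\}.$$
Define also
$$\Gamma=\{\xi\in\mathbb Z^2:||\xi|-k|\le d\},\qquad m_j(\xi)=\frac{\xi_j\times\xi}{k^2}\Big(1-\kappa\frac{|\xi+\xi_j|^2}{k^2}\Big).$$
Beam $j$ *sees* $\xi\in\Gamma$ if $|m_j(\xi)|\ge L^{-4}$ and all lattice points within distance $d$ of $\xi+\xi_j$ belong to $\mathcal A_i$.

**Lemma 3.1.** *For large $t_0$ and any $T\ge1$, the wave vectors can be chosen in their arcs so that, in every cell, every $\xi\in\Gamma$ is seen by some beam.*

*Proof.* Choose the $\xi_j$ independently and uniformly among their possible values. These values have angular spacing comparable to $L/k$. Fix a cell and $\xi\in\Gamma$, and condition on the wave vectors of all other windows. Call $j$ *blocked* if, for some rival $l$ and some sign,
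$$\big||\xi+\xi_j\pm\xi_l|-|\xi_l|\big|\le2k^{0.3}.$$

Put $k'=|\xi_l|$ and $v=\xi\pm\xi_l$. The two windows are at least $1/2$ apart in time, so $|v|\ge c\max(k,k')k^{-1/20}$. Since
$$|v+\xi_j|^2=|v|^2+k^2+2k|v|\cos\theta,$$
blocking confines $\cos\theta$ to an interval of length $Ck^{-0.65}$. It therefore confines $\theta$ to two arcs of length $Ck^{-0.325}$.

There are $O(k^{1/18})$ relevant shifts $n$, and each contributes $O(k^{1/9})$ windows. So the number of rivals is $\lesssim k^{1/6}$, and $j$ is blocked with probability at most $k^{-1/7}$. By conditional independence, $28$ or more beams of the cell are blocked with probability $O(k^{-4})$. The sum over all cells and all $\xi$ is at most $C\sum L_ik_i^{-2}<1$. Fix a choice for which at most $27$ beams are ever blocked.

The inequality $|m_j(\xi)|\ge L^{-4}$ can fail only if the angle from $\xi_j$ to $\xi$ is within $L^{-3}/3$ of $0$, $\pi$ or $\pm2\pi/3$. This excludes at most four more beams. A remaining beam sees $\xi$. ∎

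Fix $N_0\ge300$. For an increasing sequence $K_N\ge e^N$, to be chosen in Section 4, put
$$\rho(k)=k^{-N_0}\prod_{N>N_0}\min(1,K_N/k).$$
Let $M_N=K_{N_0+1}\cdots K_N$, with $M_{N_0}=1$. For $N\ge N_0$,
$$k^{-N_0}e^{-\log^2k}\le\rho(k)\le M_Nk^{-N},\qquad\rho(k)\ge k^{-N-1}\ \text{ if }k\le K_{N+2}.\tag{3.3}$$
We write $\rho_i=\rho(k_i)$ and $\rho=\rho(k(t))$. These are comparable on $I_i$.

Let $\Pi_i$ be the projection of $L^2(\mathbb T^2\times\mathbb R)$ onto the space-time frequencies $\mathcal A_i\times[-k_i^{21/20},k_i^{21/20}]$. A *control* is a sequence $g=(g_i)$ of real functions with $\Pi_ig_i=g_i$ and $\sum\rho_i^{-2}\|g_i\|^2\le1$. It defines
$$\chi=\sum_i\zeta_ig_i,\qquad\psi=\psi_0+\sum_{n\in\mathbb Z}\chi(\cdot,t+nT).\tag{3.4}$$
Each spatial Fourier mode of $\chi$ is an oscillatory shear. Bernstein's inequality gives
$$|\partial_t^\mu\nabla^\nu(\zeta_ig_i)|\le C_{\mu\nu}\,\rho_i\,k_i^{2+\nu+21\mu/20}.\tag{3.5}$$
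Hence $\psi-\psi_0$ is smooth and $T$-periodic. Its $C^{r}$ norm, for $r\le N_0/2$, tends to zero as $t_0\to\infty$, uniformly in $g$, $T$ and $(K_N)$. Weak convergence of controls implies $C^\infty$ convergence of $\psi$.

## 4. Approximate Solutions

**Lemma 4.1.** *Let $N\ge N_0$. Suppose that $k=k_i$ exceeds a threshold, which may also depend on $N$ and $M_N$. For each beam $j$ of window $i$ there are smooth functions $W_j,W_j'$, supported in $I_i$ and depending continuously on the background and the control, with the following properties.*

*(i) $W_j$ is supported in $\Sigma(2)$. Moreover $|W_j|\gtrsim1$ when $|Y|\le2/L$ and $t\in\operatorname{supp}\zeta_i$.*

*(ii) $\sum_p\langle p-\xi_j\rangle^3\big(|\hat W_j(p,t)|+k^{-1}|\partial_t\hat W_j(p,t)|\big)\lesssim1$.*

*(iii) $\|W_j'(t)\|_{H^1}\le k^{-10}$, and $h_j=P_\psi(W_j+W_j')-B(\chi,W_j)$ satisfies $\|h_j(t)\|\le k^{-N-10}$.*

*Proof.* In this proof, implicit constants may depend on $N$, $M_N$ and the order of differentiation. Put $n=N-10$ and $\xi=\xi_j$. Let $J$ be a large integer depending on $N$. On $I_i$ write
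$$\psi=\psi^\flat+\chi+\psi^r+\psi^\sharp.$$
Here $\psi^\flat$ consists of $\psi_0$ and the terms of (3.4) with $k_{i'}<k^{9/10}$. The part $\psi^\sharp$ consists of the terms with $k_{i'}>k^{10/9}$. The part $\psi^r$ consists of the remaining nontrivial translates that meet $I_i$.

*Step 1: the phase.* Let $\mathcal S$ be the class of functions on $\Sigma(3)\times I_i$ with
$$\sup_t\|\partial_t^\mu f\|_{H^{n+\nu}}\lesssim\Lambda^{\mu+\nu}\qquad\text{for all }\mu,\nu\ge0.$$
It is an algebra, and differentiation maps it into $\Lambda\mathcal S$. Since $k^{0.9\cdot1.05}\le\Lambda$, (3.5) shows that $\psi^\flat$ and its spatial derivatives up to order six belong to $\mathcal S$.

Let $u=\nabla^\perp\psi^\flat$, let $V$ be its averaged component, and put $\varpi=\xi_XV(0,s_i)$. Solve
$$2\xi\cdot\nabla\Phi=u\cdot\xi-\varpi,\qquad\Phi|_{Y=0}=0.$$
The characteristics cross the strip in length $O(L)$. So $\Phi$ is real, and $\Phi,\nabla\Phi,\nabla^2\Phi\in\mathcal S$.

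Write the $X$-component of $u$ as $V+G_X$, with $G$ periodic in $X$. Along a characteristic, $(\xi_X/\xi_Y)G_X=dG/dY-G_Y$. Also $V_t$ is bounded and $L|I_i|\le1$. Therefore
$$\Phi=\frac{\xi_X}{2\xi_Y}\int_0^Y\big(V(Y',s_i)-V(0,s_i)\big)dY'+O(1).$$
By (3.1) and (3.2),
$$-CLY^2-C\le\Phi\le-cLY^2+C.\tag{4.1}$$

*Step 2: the amplitude.* In $P_{\psi^\flat}$ replace $\Delta^{-1}$ by the differential operator
$$\mathcal R=-k^{-2}\sum_{l<J}(1+k^{-2}\Delta)^l.$$
Then $\nabla(\Delta^{-1}-\mathcal R)=\nabla\Delta^{-1}(1+k^{-2}\Delta)^J$. Conjugate by $\Theta=e^{i\xi\cdot\mathbf x-i\varpi t+\Phi}$. The conjugate of $1+k^{-2}\Delta$ maps $\mathcal S$ into $k^{-1/40}\mathcal S$. The modified operator $P_{\psi^\flat}$ becomes $-\mathcal L+\mathcal Q$, where $\mathcal L=\Delta+2i\xi\cdot\nabla$ and
$$\begin{aligned}\mathcal Qa={}&a_t+(u-2\nabla\Phi)\cdot\nabla a+\kappa\Theta^{-1}\{\mathcal R(\Theta a),\Delta\psi^\flat\}\\&+\big(k^2-k(t)^2+\Phi_t-\Delta\Phi-|\nabla\Phi|^2+u\cdot\nabla\Phi\big)a.\end{aligned}$$
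By (2.4), $\mathcal Q$ maps $\mathcal S$ into $\Lambda\mathcal S$.

For frequencies $|p|\le k^{0.99}$, the symbol of $\mathcal L$ factors as
$$-(p_Y-\lambda)(p_Y+2\xi_Y+\lambda),\qquad\lambda(p_X)=\xi_Y\Big(\sqrt{1-(2\xi_Xp_X+p_X^2)/\xi_Y^2}-1\Big).$$
Here $\lambda$ is real and $|\lambda|\le CL|p_X|$. The second factor has modulus at least $|\xi_Y|$.

Given $f\in\mathcal S$, extend it to the infinite cylinder by a fixed Sobolev extension operator. Discard the frequencies above $k^{0.99}$ and divide by $-(p_Y+2\xi_Y+\lambda)$. Call the result $\tilde f$, and set
$$\mathcal Gf=i\int_0^Ye^{i(Y-Y')\lambda(D_X)}\tilde f(\cdot,Y',t)\,dY'.$$
Then $\mathcal G$ maps $\mathcal S$ into $k^{-1}\mathcal S$. Since $0.99>39/40$, we have $\mathcal L\mathcal Gf=f+O(k^{-\infty})$.

Let $a_0=\zeta(\Lambda(t-s_i)/2)$ and $a=\sum_{l\le J}(\mathcal G\mathcal Q)^la_0$. Then $a$ is supported in $I_i$, $a-a_0\in k^{-1/40}\mathcal S$, and
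$$(-\mathcal L+\mathcal Q)a=\mathcal Q(\mathcal G\mathcal Q)^Ja_0+O(k^{-\infty}).$$
Put $W_j=\vartheta(Y)\Theta a$, where $\vartheta=1$ on $\Sigma(1)$ and $\vartheta$ is supported in $\Sigma(2)$. By (4.1), the terms with a derivative of $\vartheta$ carry a factor $e^{-cL}=O(k^{-\infty})$. For large $J$ we obtain
$$\|P_{\psi^\flat}W_j\|\lesssim k^{-2N},\qquad\|\partial_t^\mu(\nabla-i\xi)^\nu W_j\|\lesssim k^\mu\quad(\nu\le n).\tag{4.2}$$
For the leading term $\vartheta\Theta a_0$, (i) and (ii) follow from (4.1) and the uniform low-order bounds on $\psi$. Their constants do not depend on $N$. The remainder is smaller by a power of $k$, so (i) and (ii) hold beyond the threshold.

*Step 3: the rivals.* Beam $j$ is a rival of every window that contributes to $\psi^r$. Hence every frequency $p$ of $\psi^r$ satisfies $||p+\xi|-k|\ge k^{0.27}$.

Let $\tilde W$ be the part of $W_j$ with frequencies within $d$ of $\xi$. Let $\tilde\psi$ be the part of $\psi^\flat$ with frequencies at most $d$. By (3.5) and (4.2), in spatial norms,
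$$\|W_j-\tilde W\|_{H^1}\lesssim k^{2-n/4},\qquad\|\psi-\tilde\psi\|_{C^3}\lesssim k^{-n/4},$$
$$\|\psi^r\|_{C^3}\lesssim k^{-9n/10},\qquad\|\psi^\sharp\|_{C^3}\lesssim k^{-10n/9}.$$

The function $f=B(\psi^r,\tilde W)$ satisfies $\|\partial_t^\mu f\|\lesssim k^{1-0.9n+7\mu/6}$. Put
$$\mathcal G'=(\Delta+k^2)^{-1},\qquad\mathcal Q'=P_{\tilde\psi}+\Delta+k^2,\qquad W_j'=\mathcal G'\sum_{l<J}(\mathcal Q'\mathcal G')^lf.$$
Each application of $\mathcal Q'$ moves frequencies by at most $d$. So all frequencies stay at distance at least $k^{0.27}/2$ from the circle of radius $k$. There $\mathcal G'=O(k^{-1.27})$ and $\nabla\mathcal G'=O(k^{-0.27})$. Each factor $\mathcal Q'\mathcal G'$ therefore gains $k^{-1/10}$, and $\|W_j'\|_{H^1}\lesssim k^{1-0.9n}$. Finally,
$$h_j=P_{\psi^\flat}W_j+B(\psi^\sharp,W_j)+B(\psi^r,W_j-\tilde W)+B(\psi-\tilde\psi,W_j')+(\mathcal Q'\mathcal G')^Jf.$$
Since $\|B(\psi,w)\|\le C\|\psi\|_{C^3}\|w\|_{H^1}$, we get $\|h_j\|\lesssim k^{2-1.1n}$. This implies (iii), because $N\ge300$. All the formulas are finite and continuous in the data. ∎

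We now choose the $K_N$ inductively, with $K_{N+1}$ above the threshold for $(N,M_N)$. We apply the lemma with $N_0$ when $k_i<K_{N_0+2}$, and with $N>N_0$ when $K_{N+1}\le k_i<K_{N+2}$. By (3.3), $\|h_j(t)\|\le k_i^{-9}\rho_i$.

Adjoin to each beam its complex conjugate, with wave vector $-\xi_j$. We obtain real functions
$$W^0=\sum W_j,\qquad W^1=\sum W_j',\qquad h^0=\sum h_j,$$
and for large $t_0$,
$$P_\psi(W^0+W^1)=B(\chi,W^0)+h^0,\qquad\|h^0/\rho\|\le\tfrac12.\tag{4.3}$$

## 5. Removal of the Error

The adjoint of $\chi\mapsto B(\chi,W^0)$ is
$$\mathcal OZ=\{W^0,Z\}-\kappa\Delta\{\Delta^{-1}W^0,Z\}.$$

**Lemma 5.1.** *For smooth $Z$ supported in $\mathbb T^2\times\operatorname{supp}\zeta_i$,*
$$\|Z\|\lesssim k^{-1}\big(\|P_\psi^*Z\|+\|\Pi_i\mathcal OZ\|\big).$$

*Proof.* We may assume $\|P_\psi^*Z\|\le k\|Z\|$. Put
$$\mathcal E=k^{-1}\big(\|P_\psi^*Z\|+\|\Pi_i\mathcal OZ\|\big)+k^{-1/40}\|Z\|.$$
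Call a function *negligible* if its norm is $\lesssim\mathcal E$. It suffices to prove that $Z$ is negligible. The beams present in $I_i$, including conjugates, are indexed by $l\ne0$. There are $O(L)$ of them, and $|\xi_l-\xi_{l'}|\gtrsim k$ for $l\neq l'$.

*Step 1: reduction to $\Gamma$.* Let $u=\nabla^\perp\psi$. Up to a bounded operator, $-P_\psi^*=\partial_t+\Delta+k(t)^2+u\cdot\nabla$. We also have $\|\nabla Z\|\le k\|Z\|+k^{-1}\|(\Delta+k^2)Z\|$. Plancherel's theorem then gives
$$\|Z_t\|+\|(\Delta+k^2)Z\|+\|\nabla Z\|\le Ck\|Z\|.\tag{5.1}$$
Thus $Z-Z_\Gamma$ is negligible, where $Z_\Gamma=1_\Gamma(D)Z$.

A mode $p\ne0$ of $W_l$ and a mode $\xi$ of $Z$ contribute to $\mathcal OZ$ with the coefficient
$$-(p\times\xi)\big(1-\kappa|p+\xi|^2/|p|^2\big).$$
If $|p+\xi|\le3k$, this is $O(k^2\langle p-\xi_l\rangle)$. If $|\xi|\le2k$, it equals $-k^2m_l(\xi)+O(k\langle p-\xi_l\rangle^2)$. Both statements also hold for $p=0$, where the coefficient is zero. By Lemma 4.1(ii), $\Pi_iU$ is negligible, where
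$$U=\sum_lW_l\,m_l(D)Z_\Gamma.$$
Moreover $\|U_t\|\lesssim k\|Z\|$, so the time frequencies of $U$ above $k^{21/20}$ are negligible. Hence $1_{\mathcal A_i}(D)U$ is negligible.

*Step 2: the observed part of $Z$.* For a Lipschitz multiplier $\varphi$ and any $v\in\mathbb R^2$, Young's inequality gives, at each time,
$$\|\varphi(D)(\theta f)-\theta\,\varphi(D+v)f\|\le\operatorname{Lip}(\varphi)\sum_p|p-v||\hat\theta(p)|\,\|f\|.\tag{5.2}$$
Let $\beta_l$ equal $1$ within distance $k^{1/3}$ of $\xi_l$ and vanish beyond distance $2k^{1/3}$, with Lipschitz constant $k^{-1/3}$. Put $\beta_0=1-\sum_{l\ne0}\beta_l$. For a beam $j$ of window $i$, let $\Gamma_j$ be the set it sees, and put
$$\varphi_j=(1-\operatorname{dist}(\cdot,\Gamma_j)/d)_+.$$

Fix $j$ and $l$, allowing $l=0$. The multiplier $\varphi=\varphi_j\beta_l/m_j$ has size $\lesssim1$ and Lipschitz constant $\lesssim1/d$. On the lattice, $\varphi(\cdot-\xi_j)$ is supported in $\mathcal A_i$. Apply it to $U$ and use (5.2). It follows that
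$$\sum_{l'}W_{l'}\,\varphi(D+\xi_{l'}-\xi_j)\,m_{l'}(D)Z_\Gamma\tag{5.3}$$
is negligible.

For any three points $v_1,v_2,v_3$ on the circle $|v|=k$,
$$\big||v_1+v_2-v_3|^2-k^2\big|=k^{-1}|v_1-v_3|\,|v_2-v_3|\,|v_1+v_2|.$$
Suppose that a term $l'\ne j$ of (5.3) is nonzero. Then some $\xi$ with $\varphi(\xi)\ne0$ has $\xi+\xi_j-\xi_{l'}\in\Gamma$. This $\xi$ is within $2d$ of the circle, and $|\xi+\xi_j|\gtrsim k$ because $|m_j(\xi)|\gtrsim1$. The identity yields $|\xi-\xi_{l'}|\lesssim d$. So $\beta_{l'}(\xi)=1$, which forces $l'=l$.

Consequently $W_j\,(\varphi_j\beta_l)(D)Z_\Gamma$ is negligible outside the strip $\Sigma_l(2)$ of beam $l$. If $l=0$, it is negligible on the whole torus.

Fix a cell. Let $\theta$ be a cutoff equal to $1$ on its strip $|Y|\le1/L$ and supported in $|Y|\le2/L$. If $l\ne0$, multiply $\theta$ by a cutoff that vanishes on $\Sigma_l(2)$ and equals $1$ outside $\Sigma_l(3)$. By Lemma 4.1(i) and (5.2), $(\varphi_j\beta_l)(D)(\theta Z_\Gamma)$ is negligible for each beam $j$ of the cell.

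By Plancherel's theorem the same holds with $\max_j\varphi_j$ in place of $\varphi_j$. This maximum equals $1$ on $\Gamma$, by Lemma 3.1. Commuting back shows that $\theta\beta_l(D)Z_\Gamma$ is negligible. Summing over the cells, we find that $\beta_0(D)Z$ is negligible, and that $\beta_l(D)Z$ is negligible outside $\Sigma_l(3)$.

*Step 3: the part of $Z$ lying on a beam.* Fix $l\ne0$ and put $\xi=\xi_l$. On $\Sigma_l(4)$ write $\beta_l(D)Z=e^{i\xi\cdot\mathbf x}z$. Then $\|\nabla z\|+\|\Delta z\|\le Ck^{2/3}\|Z\|$. By (2.4), (5.1) and (5.2),
$$\|\mathcal Tz\|\lesssim k\mathcal E,\qquad\mathcal T=\partial_t+2i\xi\cdot\nabla+iu\cdot\xi.$$
By Step 2, this remains true after multiplying $z$ by a cutoff equal to $1$ on $\Sigma_l(3)$ and supported in $\Sigma_l(4)$.

Again write the $X$-component of $u$ as $V+G_X$. Then
$$e^{G/2}\mathcal Te^{-G/2}=\mathsf A+\mathsf S+O(k/L),\qquad\mathsf A=\partial_t+i\xi_XV,\quad\mathsf S=2i\xi\cdot\nabla.$$
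The operator $\mathsf A$ is skew and $\mathsf S$ is symmetric. For $f$ compactly supported in the strip and in time, (3.1) and (3.2) give
$$\|(\mathsf A+\mathsf S)f\|^2\ge\langle[\mathsf S,\mathsf A]f,f\rangle=-2\xi_X\xi_Y\iint V_Y|f|^2\ge\frac{ck^2}{L}\|f\|^2.$$
This dominates the $O(k/L)$ term. Hence $\beta_l(D)Z$ is also negligible in $\Sigma_l(3)$. Summing over $l$ completes the proof. ∎

Let $\mathcal K$ be the set of pairs $(g,R)$, with $g$ a control and $R$ a real function on $\mathbb T^2\times(t_0,\infty)$, such that $\|R/\rho\|\le1$ and
$$\|R\|_{L^\infty H^1}+\|R\|_{L^2H^2}+\|R_t\|_{L^2L^2}\le k(t)^{-10}\quad\text{on }[t,t+1],\ t\ge t_1.\tag{5.4}$$
This set is convex and weakly compact.

**Lemma 5.2.** *If $h$ is real and $\|h/\rho\|\le1$, there is $(g',R')\in\mathcal K$ such that*
$$P_\psi R'+B\Big(\sum\zeta_ig_i',\,W^0\Big)=h\qquad(t>t_0).\tag{5.5}$$

*Proof.* Let $Z\in C_c^\infty(\mathbb T^2\times(t_0,\infty))$, and apply Lemma 5.1 to $\zeta_iZ$. Since $|\zeta_i'|\le C\Lambda_i$,
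$$\|\zeta_iZ\|\le k_i^{-1/50}\big(\|P_\psi^*Z\|_{L^2(I_i)}+\|\Pi_i\zeta_i\mathcal OZ\|+\|Z\|_{L^2(I_i)}\big).$$
Square, multiply by $\rho_i^2$, sum, and absorb the last term. This gives
$$\|\rho Z\|^2\le\|\rho P_\psi^*Z\|^2+\sum_i\rho_i^2\|\Pi_i\zeta_i\mathcal OZ\|^2.$$
The Hahn–Banach theorem yields a solution of (5.5) with $\|R'/\rho\|^2+\sum\rho_i^{-2}\|g_i'\|^2\le1$. Interior parabolic estimates on $(t-1,t+1)$ bound the left side of (5.4) by $Ck(t)^{20-N_0}$. This proves (5.4). ∎

## 6. Superexponential Decay in Smooth Periodic Flows

We use the Kakutani–Fan–Glicksberg theorem [Gl]. It states that a set-valued map of a nonempty compact convex subset of a locally convex space into itself has a fixed point, provided its graph is closed and its values are nonempty and convex.

**Theorem 6.1.** *Let $\kappa\in\{0,1\}$ and $T\ge1$. Every $C^\infty$ neighborhood of $\psi_*$ contains a $T$-periodic $\psi$ for which (2.3) has a smooth mean-zero solution on $t\ge0$ with*
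$$0<\|w(t)\|\le e^{-t^{40}}\qquad\text{for all large }t.$$

*Proof.* Take $\psi_1=0$. Choose $N_0$ and then $t_0$ so large that every flow (3.4) lies in the given neighborhood. To $(g,R)\in\mathcal K$ assign the set of solutions $(g',R')\in\mathcal K$ of (5.5) with $h=-h^0$, where $\psi$, $W^0$ and $h^0$ are computed from $g$.

This set is convex, and it is nonempty by Lemma 5.2. The graph is closed, because weak convergence of $g$ makes the coefficients converge in $C^\infty_{\rm loc}$. At a fixed point, (4.3) shows that $W=W^0+W^1+R$ solves $P_\psi W=0$.

At each time, some beam has norm $\gtrsim1$, and the beams present have separated frequencies. So Lemma 4.1 and (5.4) give, for large $t$,
$$\|W\|\lesssim1,\qquad\|W\|_{H^{-1}}\gtrsim k^{-1},\qquad|\hat W(p)|\lesssim k^{-3}\quad(|p|\le k/2).\tag{6.1}$$
Thus $w=e^{-\phi}W$ has the stated decay. Its mean is conserved and hence zero. A time translation by a multiple of $T$ finishes the proof. ∎

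The coefficients $A_\nu$ may be arbitrarily small. So superexponential decay occurs at arbitrarily small Péclet or Reynolds number.

**Corollary 6.2.** *On $\mathbb T^3$ there are smooth time-periodic solutions of the forced Navier–Stokes equations, arbitrarily small in $C^\infty$, whose Floquet solutions are incomplete. That is, the generalized eigenvectors of the linearized period map with nonzero eigenvalues do not span a dense subspace.*

*Proof.* Take $\kappa=0$ in Theorem 6.1, and let $\mathcal U$ be the period map. Let $v$ be a generalized eigenvector of $\mathcal U^*$ with nonzero eigenvalue. Inverting $\mathcal U^*$ on the generalized eigenspace, we get
$$\langle w(0),v\rangle=\langle w(nT),(\mathcal U^*)^{-n}v\rangle\to0.$$
Now $\mathcal U^*$ is the scalar period map of $-\psi(\mathbf x,-t)$. Regard this flow as a planar flow on $\mathbb T^3$. The vertical average of the vertical component of a linearized perturbation solves the scalar equation. So $(0,0,w(0))$ is orthogonal to all the generalized eigenvectors in question. ∎

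## 7. Nonexistence of Inertial Manifolds

**Theorem 7.1.** *There are $T>0$ and a smooth $T$-periodic force for which (2.1) has a $T$-periodic solution $\bar\omega$ and a second solution $\bar\omega+w$, defined on $\mathbb R$, such that*
$$\lim_{t\to-\infty}\|w(t)\|=0,\qquad0<\|w(t)\|\le e^{-t^{40}}\quad\text{for all large }t.$$
*For no $s\ge-1$ is $\mathfrak A$ contained in a finite-dimensional Lipschitz manifold in $H^s$. In particular, there is no inertial manifold.*

The case $s=-1$ is the kinetic energy norm. We will join the unstable manifold of $\bar\omega$ to a solution of the kind found in Section 6.

From now on $\kappa=1$. Let $H$ be the real mean-zero subspace of $L^2$, and let $\mathcal B=\{b\in H:\|b\|_{H^1}\le4\}$, a compact convex subset of $H$. The following lemma is proved in the Appendix.

**Lemma 7.2.** *Let $\ell\in H^*$ and $\eta>0$. There are $\tau\in(0,1)$ and smooth pulses $\psi^b$, continuous in $b\in\mathcal B$, which are supported in $(t_1-\tau,t_1)$, have frequencies in $\mathcal P$, and have the following property. Suppose that $\|\psi-\psi_*-\psi^b\|_{C^{10}}\le1$ on this interval, and let $S$ be the solution operator of (2.2) or (2.3) across it. Then*
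$$\|Sv-v-\ell(v)b\|_{H^{1/2}}\le\eta\qquad(v\in H,\ \|v\|_{H^1}\le1).$$

*Proof of Theorem 7.1.* *Step 1: an unstable oscillatory shear.* Let $\mathsf L=\Delta-B(\psi_*,\cdot)$. For $A_2=A_3=0$ and large $A_1$, this operator has an eigenvalue with positive real part. This is the classical instability of Kolmogorov flow to waves longer than its period [MeS, Yu1].

Choose $\beta>0$ so that no eigenvalue has real part $\beta$ and some have larger real part. Split $H=E\oplus E'$ spectrally, with the finite-dimensional space $E$ corresponding to $\operatorname{Re}\lambda>\beta$.

The functions of $y$ alone reduce $\mathsf L$ and decay, so $E\perp\Delta\psi_*$. The trace of $\mathsf L|_E$ is positive, so some $v\in E$ satisfies
$$0<\langle\mathsf Lv,v\rangle=-\|\nabla v\|^2+\langle\{\Delta^{-1}v,v\},\Delta\psi_*\rangle.$$
Hence $\{\Delta^{-1}v,v\}\notin E$. The splitting and the existence of such a $v$ persist for small nonzero $A_2,A_3$, which we now fix.

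The local strong unstable manifold of (2.2) at $\psi_*$ is the graph of a map $\sigma_*$ from a ball of $E$ to $E'$. By invariance, $\sigma_*$ cannot vanish identically near $0$. Choose $v_*$ with $\sigma_*(v_*)\ne0$ in the ball of radius $r$ fixed below. Choose $\ell\in H^*$ with
$$\ell|_E=0,\qquad\ell(\sigma_*(v_*))=1.$$

The remaining parameters are chosen in this order:

1. a large $t_0$;
2. a small $\varepsilon\le1/t_0$, depending only on $t_0$;
3. the pulses of Lemma 7.2, with $\eta=\varepsilon^2$;
4. a large $T$;
5. the wave vectors and the numbers $K_N$.

For $b\in\mathcal B$ and a control $g$, the periodic flow is
$$\bar\psi=\psi_*+\sum_{n\in\mathbb Z}(\psi^b+\chi)(\cdot,t+nT).$$

*Step 2: the past.* Choose an equivalent product norm and $\gamma>0$ such that, for $s\geq0$,
$$\|e^{-s\mathsf L}|_E\|\le e^{-(\beta+\gamma)s},\qquad\|e^{s\mathsf L}|_{E'}\|\le e^{(\beta-\gamma)s}.$$
An $(r,\alpha)$-*graph* is the graph of an $\alpha$-Lipschitz map $\sigma$ from the $r$-ball of $E$ to $E'$, with $\sigma(0)=0$. The distance between two graphs is $\sup|\sigma(v)-\sigma'(v)|/|v|$. Below, $o(1)$ refers to $t_0\to\infty$ and is uniform in the later choices.

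Consider the solution operator of (2.2) about $\bar\psi$ over a pulse-free interval of length $s\in[1,2]$. It fixes $0$, and on the $r'$-ball its derivative is $e^{s\mathsf L}+O(r')+o(1)$. For a small fixed $r$ and all $r'\le r$, the standard graph transform estimates [HPS] give:

- The image of an $(r',1)$-graph contains a $(\min(r,e^\beta r'),1)$-graph.
- Distances between graphs contract by a fixed factor, and $\sigma_*$ moves by $o(1)$.
- A Lipschitz constant $\alpha\le1$ is replaced by at most $e^{-\gamma}\alpha+O(r')+o(1)$.

Next consider one unit of pulse-free time followed by the pulse. By smoothing and Lemma 7.2, its derivative at $0$ is $(1+b\otimes\ell)e^{\mathsf L}+o(1)$ in operator norm. The main term is uniformly bounded and equals $e^{\mathsf L}$ on $E$. Hence there are $\alpha>0$, independent of $t_0$, and a small $r'>0$, depending on the pulses, such that this map transforms $(r',\alpha)$-graphs into $(r',1)$-graphs. It expands the $E$-component on such graphs, and increases distances between them by at most a fixed factor.

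For large $T$, the map over the period $[t_1-T,t_1]$ is therefore a contraction on $(r',1)$-graphs. Its fixed graph depends continuously on $(b,g)$. Each point of it has a backward orbit tending to $0$.

Carry this graph from time $t_1-T$ to time $t_1-\tau$. The image contains an $(r,1)$-graph, which is close to $\sigma_*$ when $t_0$ and $T$ are large. Let $w_-=w_-(b,g)$ be its point over $v_*$. Then $w_-$ is continuous in $(b,g)$ and lies on a solution tending to $0$ as $t\to-\infty$. By smoothing and the smallness of $r$,
$$\|w_-\|_{H^1}\le1,\qquad\ell(w_-)\ge\tfrac12.$$

*Step 3: the future.* Apply Sections 3–5 with
$$\psi_1=\sum_{n\ge1}\psi^b(\cdot,t-nT).$$
The flow $\psi$ of (3.4) then agrees with $\bar\psi$ for $t\ge t_1$. The function $\psi_1$ vanishes before $t_1+T-1$. So the largeness conditions on $k$ hold in the early windows by the choice of $t_0$, and in all other windows by the choice of $T$. They are uniform in $b$.

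Let $S$ be the solution operator of (2.2) about $\bar\psi$ across $(t_1-\tau,t_1)$. Given $(b,g,R)\in\mathcal B\times\mathcal K$, define the mismatch
$$e=\varepsilon^{-1}\big(Sw_--w_--\ell(w_-)b\big),\qquad\|e\|_{H^{1/2}}\le\varepsilon.$$
For $t\ge t_1$ put
$$W^2=\zeta(2(t-t_1))\,e^{(t-t_1)\Delta}e,\qquad W=W^0+W^1+R+W^2,$$
and set
$$h=-h^0-1_{t>t_1}\big(P_\psi W^2+\varepsilon e^{-\phi}\{\Delta^{-1}W,W\}\big).$$

The function $W^2$ is supported in $[t_1,t_1+1]$, and $\|P_\psi W^2\|\le C(t_0)\varepsilon$. Since $\|\nabla\Delta^{-1}W\|_{L^\infty}\le C\|W\|_{H^{1/2}}$, the bracket has norm at most $Ck(t)^3$ on $[t,t+1]$. The first lower bound in (3.3) does not involve the $K_N$. Hence
$$\|h/\rho\|\le\tfrac12+C(t_0)\varepsilon\le1$$
for small $\varepsilon$.

Let $z$ be the mean-zero part of $(W^0+W^1+R)(t_1)$. For small $\varepsilon$ we also have $\|\varepsilon z\|_{H^1}\le1$. Therefore
$$b'=\frac{\varepsilon z-w_-}{\ell(w_-)}\in\mathcal B.$$
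Assign to $(b,g,R)$ all triples $(b',g',R')$ with $(g',R')\in\mathcal K$ solving (5.5). The values are nonempty and convex. On $\mathcal K$, weak convergence implies strong convergence of $R$ in $L^2_{\rm loc}H^1$ for $t\ge t_1$, and of $R(t_1)$ in $L^2$. This follows from (5.4) and the Aubin–Lions lemma. So the graph is closed and there is a fixed point.

At the fixed point, (4.3) and (5.5) give
$$P_\psi W=-\varepsilon e^{-\phi}\{\Delta^{-1}W,W\}\qquad(t>t_1).$$
Thus $w=\varepsilon e^{-\phi}W$ solves (2.2). Its mean is conserved and hence zero. Moreover,
$$w(t_1)=\varepsilon z+\varepsilon e=w_-+\ell(w_-)b+\varepsilon e=Sw_-.$$
So $w$ continues the solution of Step 2. The bounds (6.1) hold for large $t$, and the first assertion follows with $\bar\omega=\Delta\bar\psi$.

*Step 4: the attractor.* The points $\bar\omega(0)+w(nT)$ belong to $\mathfrak A$. By smoothing, they converge to $\bar\omega(0)$ in every $H^s$. For $s\ge-1$, (6.1) shows that each Fourier coefficient of
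$$v_n=w(nT)/\|w(nT)\|_{H^s}$$
tends to zero. Hence $v_n\rightharpoonup0$ in $H^s$. If a finite-dimensional Lipschitz manifold contained $\mathfrak A$, some bounded projection $\Pi$ of finite rank would satisfy $\|\Pi v_n\|_{H^s}\ge c>0$ for large $n$. This is a contradiction. ∎

**Remark 7.3.** Two distinct solutions of an ordinary differential equation with a uniformly Lipschitz vector field approach each other at most exponentially. So the dynamics on this attractor is not conjugate to such an equation by any uniformly bi-Lipschitz, or even bi-Hölder, change of variables.

## 8. Appendix

The proof of Lemma 7.2 uses Lie brackets of fast controls, as in Agrachev and Sarychev [AS]. The diagonal commutators below were used for Galerkin truncations by Bedrossian and Punshon-Smith [BP]. In this section $k,l,m$ denote nonzero lattice vectors.

*Proof of Lemma 7.2.* Put $X_p=-B(e_p,\cdot)$, so that
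$$X_pe_k=(p\times k)\big(1-|p|^2/|k|^2\big)e_{k+p}.$$
Consider finite products of operators $\exp(cX_p+\bar cX_{-p})$ with $p\in\mathcal P$, where the coefficients $c$ depend continuously on a parameter in a compact set. These are solution operators of $\partial_sw+B(\psi,w)=0$ for continuous families of smooth pulses.

Call a strongly continuous family of operators on $H$ *reachable* if such products approximate it uniformly in the parameter and on any given compact subset of $H$. Limits of reachable families are reachable. So are products: approximate the outer factor first, and then the inner one.

*Step 1: sign changes.* The commutator $[X_p,X_{-p}]$ is the odd multiplier
$$d_p(k)=(p\times k)^2\Big(1-\frac{|p|^2}{|k|^2}\Big)|p|^2\Big(\frac1{|k-p|^2}-\frac1{|k+p|^2}\Big),$$
taken to be zero when $p\times k=0$.

On each lattice line $k+\mathbb Zp$ the operators $X_{\pm p}$ are bounded. So the commutator product formula for $X_p+X_{-p}$ and $i(X_p-X_{-p})$ converges in norm on each line. Every factor preserves the form $\sum(1-|p|^2/|k|^2)|w_k|^2$. On all but finitely many lines this form lies between $\frac34\sum|w_k|^2$ and $\sum|w_k|^2$. The products are therefore uniformly bounded and converge strongly. Hence $e^{isd_p(D)}$ is reachable for every real $s$.

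As a rational function of $p$, $d_p(k)$ has a pole along the complex line $k+\mathbb C(i,1)$. No $d_p(l)$ with $l\ne\pm k$ has this pole. These functions are therefore linearly independent, with one $k$ taken from each pair $\pm k$. They remain so on $\mathcal P$, since no nonzero polynomial vanishes on $\mathcal P$.

We can thus reach unitary multipliers with any prescribed odd phases on a finite set of modes. Passing to a strong limit, we reach the operator $J_k$ that changes the sign of the modes $\pm k$ and fixes all others.

*Step 2: transfers between two modes.* Write $N_{mk}(c)w=cw_ke_m+\text{c.c.}$ Let $k,m$ be nonparallel, with $p=m-k\in\mathcal P$ and $|p|\ne|k|$. For $X=c'X_p+\bar c'X_{-p}$, the operator
$$X-J_kXJ_k-J_mXJ_m+J_kJ_mXJ_kJ_m$$
retains only the entries joining $\pm k$ to $\pm m$. For a suitable $c'$ it equals
$$Y_{km}(c)=N_{mk}(c)-r(k,m)N_{km}(\bar c),\qquad r(k,m)=\frac{1-|p|^2/|m|^2}{1-|p|^2/|k|^2}.$$
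Since $\|e^{sX}\|\le e^{C|s|}$, Trotter's formula shows that $e^{Y_{km}(c)}$ is reachable.

For nonparallel $k,l$ and large generic $m$,
$$[Y_{ml}(c),Y_{km}(1)]=N_{lk}(c)-r(k,m)r(m,l)N_{kl}(\bar c).$$
As $m\to\infty$ along a generic ray,
$$r(k,m)r(m,l)\to\frac{|k|^2\,m\cdot k}{|l|^2\,m\cdot l}.$$
The limit depends on the ray. So a real linear combination of two such commutators equals $N_{lk}(c)$. The finite-dimensional product formulas show that $1+N_{lk}(c)$ is reachable.

*Step 3: operators of rank one.* By truncation we may assume that $\ell$ and all the $b$ involve a fixed finite set of modes. Let $f$ be the normalized function $\cos m\cdot\mathbf x$, with $m$ parallel to none of them. By Step 2, the maps $v\mapsto v+\delta\ell(v)f$ and $v\mapsto v+\delta^{-1}\langle v,f\rangle b$ are reachable. Their composition is
$$v\mapsto v+\ell(v)b+\delta\ell(v)f+\delta^{-1}\langle v,f\rangle b.$$
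Take $\delta$ small and then $m$ large. It follows that the family $1+b\otimes\ell$ is reachable.

*Step 4: viscosity and nonlinearity.* The targets $v+\ell(v)b$ form a bounded set in $H^1$. Choose $\tau$ so small that the evolution without a pulse moves them by at most $\eta/2$ in $H^{1/2}$ within time $\tau$. For times in $[\tau/2,\tau]$, this evolution is uniformly Lipschitz from bounded sets of $L^2$ to $H^{1/2}$. So it suffices to reach the targets with arbitrary $L^2$ accuracy in an arbitrarily short time $\tau'$.

Take a family of pulses from Step 3, compress it to duration $\tau'$, and multiply it by $1/\tau'$. In rescaled time, all the other terms of (2.2) or (2.3) carry a factor $\tau'$. The enstrophy estimate bounds $\|w\|$ and $\tau'\int\|\nabla w\|^2ds$. The solution $w^0$ with $\tau'=0$ is bounded in $H^1$. The energy estimate for the difference is
$$\frac d{ds}\|w-w^0\|^2\le C\|w-w^0\|^2+C\tau'\big(1+\|w\|_{H^1}\big).$$
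Hence $\|w-w^0\|^2\le C\sqrt{\tau'}$, uniformly in $v$, $b$ and $\psi$. This completes the proof. ∎

## References

[AS] A. Agrachev, A. Sarychev, *Navier–Stokes equations: controllability by means of low modes forcing*, J. Math. Fluid Mech. 7 (2005).

[BP] J. Bedrossian, S. Punshon-Smith, *Chaos in stochastic 2d Galerkin-Navier–Stokes*, Comm. Math. Phys. 405 (2024).

[Da] E. B. Davies, *Semi-classical states for non-self-adjoint Schrödinger operators*, Comm. Math. Phys. 200 (1999).

[DSZ] N. Dencker, J. Sjöstrand, M. Zworski, *Pseudospectra of semiclassical (pseudo-)differential operators*, Comm. Pure Appl. Math. 57 (2004).

[EKZ] A. Eden, V. Kalantarov, S. Zelik, *Counterexamples to regularity of Mañé projections in the theory of attractors*, Russian Math. Surveys 68 (2013).

[FST] C. Foias, G. Sell, R. Temam, *Inertial manifolds for nonlinear evolutionary equations*, J. Differential Equations 73 (1988).

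[GG] C. Gal, Y. Guo, *Inertial manifolds for the hyperviscous Navier–Stokes equations*, J. Differential Equations 265 (2018).

[Gl] I. Glicksberg, *A further generalization of the Kakutani fixed point theorem, with application to Nash equilibrium points*, Proc. Amer. Math. Soc. 3 (1952).

[HPS] M. Hirsch, C. Pugh, M. Shub, *Invariant Manifolds*, Lecture Notes in Math. 583, Springer, 1977.

[Ku] P. Kuchment, *Floquet Theory for Partial Differential Equations*, Birkhäuser, 1993.

[KZ] A. Kostianko, S. Zelik, *Inertial manifolds for 1D reaction-diffusion-advection systems. Part II: periodic boundary conditions*, Commun. Pure Appl. Anal. 17 (2018).

[LL] Y. C. Li, Z. Lin, *A resolution of the Sommerfeld paradox*, SIAM J. Math. Anal. 43 (2011).

[MD] C. Miles, C. Doering, *Diffusion-limited mixing by incompressible flows*, Nonlinearity 31 (2018).

[MeS] L. Meshalkin, Ya. Sinai, *Investigation of the stability of a stationary solution of a system of equations for the plane movement of an incompressible viscous liquid*, J. Appl. Math. Mech. 25 (1961).

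[MPS] J. Mallet-Paret, G. Sell, *Inertial manifolds for reaction diffusion equations in higher space dimensions*, J. Amer. Math. Soc. 1 (1988).

[Ro] K. Rowan, *Superexponential dissipation enhancement on $\mathbb T^d$*, preprint, 2025.

[VN] T. N. H. Vu, T. H. Nguyen, *Periodicity and inertial manifolds for Navier–Stokes flows on $d$-spheres*, arXiv:2610.11084.

[Yu1] V. Yudovich, *Example of the generation of a secondary stationary or periodic flow when there is loss of stability of the laminar flow of a viscous incompressible fluid*, J. Appl. Math. Mech. 29 (1965).

[Yu2] V. Yudovich, *Eleven great problems of mathematical hydrodynamics*, Moscow Math. J. 3 (2003).

[Ze] S. Zelik, *Attractors. Then and now*, arXiv:2208.12101.
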